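\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\F}{\mathbb F}
\newcommand{\cW}{\mathcal W}
\newcommand{\bG}{\mathbf G}
\newcommand{\e}{\varepsilon}
\newcommand{\s}{\sigma}
\newcommand{\br}[1]{\langle #1\rangle}

\begin{document}

\begin{center}
{\Large\bf Non-Borel Isomorphism of Whirly\\[2pt] Interval Exchange Transformations}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that measure theoretic isomorphism of interval exchange transformations is not a Borel relation. For a fixed permutation of $64$ letters, the pairs of length vectors that give isomorphic transformations form a complete analytic set. This is already so for transformations that are uniquely ergodic, uniformly whirly and of rank at most two. The bound on the rank is optimal, because isomorphism of rank one transformations is Borel. Isomorphism of translation flows in a suitable stratum is also complete analytic. The construction is explicit.
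\end{abstract}

\section*{}
\indent\indent Many properties of a typical interval exchange transformation are known. It is uniquely ergodic by H.~Masur \cite{Ma} and W.~A.~Veech \cite{V82}, and it is rigid and of rank one by W.~A.~Veech \cite{V84}. A.~Avila and G.~Forni \cite{AF} proved that it is weakly mixing unless the permutation is a rotation. J.~Chaika \cite{Ch} proved that it is disjoint from any ergodic transformation given in advance. For three intervals, Y.~Wu \cite{Wu} showed that it is whirly, and J.~Chaika and A.~Eskin \cite{CE} showed that its self-joinings form a Poulsen simplex. All these properties are invariants of isomorphism. The question behind them is whether interval exchange transformations can be classified by invariants.

For general ergodic transformations the answer is negative. G.~Hjorth \cite{Hj} and M.~Foreman and B.~Weiss \cite{FW1} ruled out countable structures as complete invariants. M.~Foreman, D.~Rudolph and B.~Weiss \cite{FRW} proved that isomorphism is not even a Borel relation. This was extended to diffeomorphisms of the torus by M.~Foreman and B.~Weiss \cite{FW2}, and to weakly mixing diffeomorphisms by P.~Kunde \cite{Ku}. These constructions use more and more towers as they proceed. An ergodic interval exchange has finite rank and is given by finitely many real numbers, and one might expect a classification in this case. We show that there is none. To our knowledge, non-Borelness was not known for interval exchanges, or for transformations of any bounded rank. Section 1 gives the definitions and the main theorem. Section 2 realizes a class of stacking constructions as interval exchanges. Section 3 attaches two such constructions to each tree and decides when they are isomorphic.

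\section{Introduction}
\indent\indent Let $\Lambda_N$ be the simplex of positive vectors $\lambda\in\mathbb R^N$ with sum $1$, and let $\pi$ be a permutation of $N$ letters. The interval exchange transformation $T_{\lambda,\pi}$ cuts $[0,1)$ into consecutive intervals of lengths $\lambda_1,\dots,\lambda_N$ and translates the $i$th one to position $\pi(i)$. It preserves Lebesgue measure. We write $T\cong T'$ if $\Phi T=T'\Phi$ for some isomorphism $\Phi$ of the underlying probability spaces. No regularity beyond measurability is asked of $\Phi$.

\medskip
\noindent{\bf Whirly Automorphism, Rank.} Let $(E_n)_{n\ge1}$ be dense in the measure algebra of a standard probability space $(X,\mu)$. The weak topology on $\mathrm{Aut}(X,\mu)$ is given by the metric $\sum_n2^{-n}\mu(SE_n\triangle TE_n)$. Let $U_\e$ be the open ball of radius $\e$ about the identity.

\begin{definition}[Whirly: E.~Glasner, B.~Weiss \cite{GW}; Uniformly Whirly: Y.~Wu \cite{Wu}]
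A rigid automorphism $T$ is \emph{whirly} if
$$\sup\{\mu(T^nE\cap F):\ T^n\in U_\e\}>0$$
for all $\e>0$ and all sets $E,F$ of positive measure. It is \emph{uniformly whirly} if this supremum has a positive lower bound that depends only on $\e$, $\mu(E)$ and $\mu(F)$.
\end{definition}

A whirly automorphism is weakly mixing, and the weak closure of its powers has no nontrivial spatial factor \cite{GTW,GW}.

\begin{definition}[Rank]
$T$ has \emph{rank at most $r$} if every finite partition can be approximated arbitrarily well by unions of levels of $r$ disjoint Rokhlin towers.
\end{definition}

\noindent{\bf Analytic Sets.} A subset of a Polish space is \emph{analytic} if it is a continuous image of a Polish space or is empty. It is \emph{complete analytic} if, in addition, every analytic subset of $\N^{\N}$ is its preimage under a continuous map. A complete analytic set is not Borel. A \emph{tree} is a nonempty set $\Gamma$ of finite sequences from $\N=\{0,1,\dots\}$ that is closed under initial segments. The trees form a closed subset of $2^{\N^{<\N}}$.

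\begin{theorem}[see A.~S.~Kechris \cite{Kec}, 27.1]\label{IF}
The set of trees with an infinite branch is complete analytic.
\end{theorem}

\begin{theorem}[M.~Foreman, D.~Rudolph, B.~Weiss \cite{FRW}]\label{FRW}
Isomorphism of ergodic automorphisms is complete analytic. Its restriction to automorphisms of rank one is Borel.
\end{theorem}

Since almost every irreducible interval exchange has rank one, isomorphism is Borel on a subset of $\Lambda_N$ of full measure. Our main result is that it is not Borel on the whole simplex. The proof does not use Theorem \ref{FRW}, and it gives a new proof of the first half of that theorem.

\begin{theorem}\label{Main}
There are an irreducible permutation $\pi$ of $64$ letters and continuous maps $\Gamma\mapsto\lambda(\Gamma)$, $\Gamma\mapsto\lambda'(\Gamma)$ from the space of trees to $\Lambda_{64}$ with the following properties.
\begin{enumerate}
\item[(i)] $T_{\lambda(\Gamma),\pi}$ and $T_{\lambda'(\Gamma),\pi}$ are uniquely ergodic, uniformly whirly, and of rank at most two.
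\item[(ii)] They are isomorphic if and only if $\Gamma$ has an infinite branch.
\end{enumerate}
Consequently the set $\{(\lambda,\lambda')\in\Lambda_{64}^2:\ T_{\lambda,\pi}\cong T_{\lambda',\pi}\}$ is complete analytic, and it is not Borel.
\end{theorem}

\noindent{\bf Outline of the proof of Theorem \ref{Main}.}

First, we consider constructions with four towers of equal height. Each new tower is a long run of one old tower, followed by an equally long run of a cyclic shift of one old tower. Every such construction is isomorphic to an exchange of $64$ intervals (Proposition \ref{Real}). The interval exchange is built over a rotation. Twelve intervals control its behavior, and they can be reused at every stage.

Second, we turn a tree into a system of linear equations over $\F_2$ whose unknowns are divided into levels. The system has a solution with finite support on each level exactly when the tree has an infinite branch. We write the equations into two constructions $T$ and $T'$. A solution then gives an explicit isomorphism, which shifts different towers by different amounts.

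Finally, we recover a solution from an arbitrary isomorphism $\Phi$. Both $T$ and $T'$ have a symmetry $\Theta$ of order two. Certain powers of $T$ and $T'$ act as $\Theta$ followed by a random shift that is constrained by the equations. Since $\Phi$ intertwines these powers, the failure of $\Phi$ to commute with $\Theta$ records a solution.

\medskip
\noindent{\bf Questions:} What is the least $N$ for which isomorphism of $N$-interval exchanges is not Borel? Does Theorem \ref{Main} hold for every irreducible permutation of large genus?

\section{The Space of Stacking Constructions}
\indent\indent Let $\Sigma=(\Z/2)^2$, with basis $f_1,f_2$. We call its elements \emph{sheets}. Let $\cW$ be the group of bijections of $\Sigma\times\Z$ of the form
$$G(\s,z)=(\s+v(G),\ z+g(\s)),\qquad v(G)\in\Sigma,\quad g:\Sigma\to\Z .$$
We call $v(G)$ the \emph{sheet part} and $g$ the \emph{shift} of $G$. The map $v$ is a homomorphism. The element $\tau(\s,z)=(\s,z+1)$ is central. We also write $f_i$ for $(\s,z)\mapsto(\s+f_i,z)$. The group $\cW$ acts on $\Sigma\times\Z/h$ for every $h$.

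Fix once and for all
$$h_0=64,\qquad q_k=2^{k+10}h_{k-1},\qquad h_k=q_kh_{k-1},\qquad e_k=h_k/2\qquad(k\ge1).$$
Thus $e_k$ is a multiple of $h_{k-1}$. Let $X_k=\Sigma\times\Z/h_k$. The sets $\{\s\}\times\Z/h_k$ are the \emph{towers of stage $k$}. The \emph{bit} $\xi(\s,z)$ of a point of $X_k$ is $0$ if $0\le z<e_k$, and is $1$ if $e_k\le z<h_k$.

\begin{definition}[Stacking Construction]
Given $\bG=(G_k)_{k\ge1}\in\cW^{\N}$, define $p_k:X_k\to X_{k-1}$ by
$$p_k(\s,z)=G_k^{\,\xi(\s,z)}(\s,\ z\bmod h_{k-1}).$$
Let $X=X_\bG$ be the inverse limit of these maps, and let $\mu$ be the limit of the uniform measures.
\end{definition}

For $x=(x_k)\in X$ write $x_k=(\s_k,z_k)$ and $\xi_k=\xi(x_k)$. If $g_k$ is the shift of $G_k$, then
\begin{equation}\label{down}
\s_{k-1}=\s_k+\xi_kv(G_k),\qquad z_{k-1}\equiv z_k+\xi_kg_k(\s_k)\pmod{h_{k-1}} .
\end{equation}
Each half of $X_k$ projects uniformly onto $X_{k-1}$. Hence
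\begin{equation}\label{indep}
x_k,\ \xi_{k+1},\ \xi_{k+2},\dots\ \text{ are independent and uniformly distributed.}
\end{equation}
Let $B_k$ be the set of $x$ for which $z_k$ is within $20k\,h_{k-1}$ of a multiple of $e_k$, and put
$$Z_k=X\setminus\bigcup_{l>k}B_l .$$
Since $\mu(B_k)\le82k/q_k$, we have $\mu(Z_0)>99/100$ and $\mu(Z_k)\to1$.

If $x\in Z_k$ and $|t|\le h_k$, then $\tau^tx_l$ has the same bit as $x_l$ for all $l>k$. So the points $\tau^tx_l$, $l\ge k$, are compatible under the projections. Taking $t=1$ defines almost everywhere an automorphism $T=T_\bG$ of $(X,\mu)$, and
\begin{equation}\label{power}
(T^tx)_l=\tau^tx_l\qquad(x\in Z_k,\ |t|\le h_k,\ l\ge k).
\end{equation}
In this situation $T^tx$ and $x$ have the same bits at all stages above $k$.

\begin{lemma}\label{Parity}
Let $x\notin B_k$, and let $D=\sum_{j=1}^kc_je_j$ with integers $c_j$ such that $|c_j|\le20j$ for $j<k$. Then $\xi(\tau^Dx_k)\equiv\xi_k+c_k\pmod2$.
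\end{lemma}
\begin{proof}
The terms with $j<k$ add up to at most $20k\,h_{k-1}$ in absolute value, so they do not change the bit. Adding $e_k$ reverses it.
\end{proof}

The rest of this section proves the following.

\begin{proposition}\label{Real}
There are a permutation $\pi$ of $64$ letters and a continuous map $\bG\mapsto\lambda_\bG$ from $\cW^{\N}$ to $\Lambda_{64}$ such that $T_\bG\cong T_{\lambda_\bG,\pi}$. If $T_\bG$ is ergodic, then $T_{\lambda_\bG,\pi}$ is uniquely ergodic.
\end{proposition}

\noindent{\bf A family of interval exchanges.} For each sheet, consider the element of $\cW$ that adds $1$ to $z$ on that sheet and fixes the other sheets. Call these four elements $R_3,\dots,R_6$. Put $R_1=f_1$, $R_2=f_2$ and $R_{j+6}=R_j$ for $1\le j\le6$.

A \emph{parameter} consists of a number $\alpha\in[\frac1{60},\frac1{50}]$ and half-open intervals $I_1,\dots,I_{12}$. Each $I_j$ is obtained from $[\frac{4j-3}{60},\frac{4j-1}{60})$ by moving each endpoint to the right by at most $\frac1{50}$. The $I_j$ are nonempty, have disjoint closures, and lie in $(0,1-\alpha)$. For $\theta\in[0,1)$ let $A(\theta)=\tau R_j$ if $\theta\in I_j$, and let $A(\theta)=\tau$ if $\theta$ lies in no $I_j$.

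Let $Y$ be the set of $(\theta,\s,z)$ such that $z$ is a nonnegative integer smaller than the shift of $A(\theta)$ at $\s$. Define $S:Y\to Y$ by
$$S(\theta,\s,z)=\begin{cases}(\theta,\s,z+1)&\text{if this point is in }Y,\\ (\theta+\alpha\bmod1,\ \s+v(A(\theta)),\ 0)&\text{otherwise.}\end{cases}$$
The part $z=1$ of $Y$ consists of eight intervals. The part $z=0$ consists of four copies of $[0,1)$. Cut the copy on sheet $\s$ at $1-\alpha$ and at the endpoints of the six $I_j$ for which $R_j$ moves that sheet. This gives $4\cdot14+8=64$ intervals, and $S$ is a translation on each. Lay them end to end in a fixed order and rescale. The order of their images is the same for all parameters. So $S$ becomes $T_{\lambda,\pi}$, with $\pi$ fixed and $\lambda$ a continuous function of the parameter.

\medskip
\noindent{\bf Periodic parameters.} Suppose that $\alpha=P/Q$ in lowest terms and that all endpoints are multiples of $1/Q$. For $0\le t<Q$, \emph{cell $t$} is the interval of length $1/Q$ that begins at $t\alpha\bmod1$. Write $A(t)$ for the value of $A$ on it, and
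$$A[s,t)=A(s)A(s+1)\cdots A(t-1).$$
Let $s_j$ and $t_j$ be the numbers of the cells that begin at the left and right endpoints of $I_j$. Then $A(s_j)=\tau R_j$ and $A(t_j)=\tau$. We call the parameter \emph{admissible of height $h$} if the following hold.
\begin{enumerate}
\item[(A1)] $A[0,Q)=\tau^h$.
\item[(A2)] $s_j<t_j$, the \emph{blocks} $[s_j,t_j]$ are pairwise disjoint, and the product $H_j=A[s_j+1,t_j)$ commutes with $R_j$.
\item[(A3)] The products $U_j=A[0,s_j)$ have a common sheet part for $3\le j\le6$, and a common sheet part for $9\le j\le12$.
\end{enumerate}
For such a parameter, and $\theta$ in cell $t$, put
$$\psi(\theta,\s,z)=A[0,t)(\s,z)\in\Sigma\times\{0,\dots,h-1\}.$$
The definitions and (A1) give $\psi S=\tau\psi$ modulo $h$. The space $Y$ is a union of $4h$ copies of cells, and $\psi$ maps these copies bijectively to the points of $\Sigma\times\Z/h$.

The parameter $\alpha=\frac1{60}$, $I_j=[\frac{4j-3}{60},\frac{4j-1}{60})$ is admissible of height $64$. Indeed $H_j=\tau R_j$, each $U_j$ has sheet part zero, and $R_1^2\cdots R_{12}^2=\tau^4$.

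\begin{lemma}\label{Step}
Let an admissible parameter of height $h=h_{k-1}$ be given, with denominator $Q$ and with $L$ integers in its blocks. Let $q=q_k$, $K=q-7$ and $G_k\in\cW$. There is an admissible parameter of height $h_k$, with denominator $Q'>KQ$, such that:
\begin{enumerate}
\item[(a)] $\alpha'=\alpha+1/(QQ')$, and each endpoint moves right by less than $1/Q$;
\item[(b)] the new blocks contain at most $60hQ$ integers;
\item[(c)] for $\theta$ outside a set of measure $L/Q+70h/K$, we have $A'(\theta)=A(\theta)$, and $p_k\psi'=\psi$ at all points above $\theta$.
\end{enumerate}
\end{lemma}

We apply the lemma for $k=1,2,\dots$, starting with the parameter above. The denominators then satisfy $\sum_kQ_k^{-1}<\frac1{50}$, so by (a) we stay in the allowed range of parameters.

\begin{proof}
Choose $1\le Q^*\le Q$ with $PQ^*\equiv-1\pmod Q$. Put $Q'=KQ+Q^*$ and $P'=(PQ'+1)/Q$. Then $\alpha'=P'/Q'$ is in lowest terms and equals $\alpha+1/(QQ')$.

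Write the number of a new cell as $t=nQ+u$ with $0\le u<Q$, and call $n$ its \emph{pass}. The passes $0,\dots,K-1$ have $Q$ cells each, and pass $K$ has $Q^*$ cells. The new cell $t$ begins at $u\alpha+t/(QQ')\bmod1$. This point lies in the old cell $u$, and it moves to the right as $n$ increases.

We shall choose integers $n_j\ge0$ and $c_j\ge1$ with $n_j+c_j<n_{j+1}$ and $n_{12}+c_{12}<K$. Define the new intervals by
$$s_j'=s_j+n_jQ,\qquad t_j'=t_j+(n_j+c_j)Q .$$
Then (a) holds. We have $A'(nQ+u)=A(u)$ unless $u$ is an endpoint of a block, and
$$\big(A'(nQ+s_j),\,A'(nQ+t_j)\big)=\begin{cases}(\tau,\ \tau R_j)& n<n_j,\\ (\tau R_j,\ \tau R_j)& n_j\le n<n_j+c_j,\\ (\tau R_j,\ \tau)& n\ge n_j+c_j.\end{cases}$$
The third pair is the old one. Since $H_j$ commutes with $R_j$, the product over the $j$th block in pass $n$ is unchanged in the first and third cases. In the second case it is multiplied on the left by $R_j$.

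Put $\gamma_j=U_jR_jU_j^{-1}$. The product over pass $n<K$ is $\gamma_j\tau^h$ if $n_j\le n<n_j+c_j$ for some $j$, and is $\tau^h$ otherwise. The product over pass $K$ is $V=A[0,Q^*)$. Hence
\begin{equation}\label{total}
A'[0,Q')=\tau^{Kh}C_1C_2V,\qquad C_1=\gamma_1^{c_1}\cdots\gamma_6^{c_6},\quad C_2=\gamma_7^{c_7}\cdots\gamma_{12}^{c_{12}} .
\end{equation}

We now choose the $c_j$. The shifts of $U_j$ and $V$ lie in $[0,h]$. So $\gamma_1,\gamma_2,\gamma_7,\gamma_8$ are involutions with shifts in $[-h,h]$, and their sheet parts are $f_1,f_2,f_1,f_2$. By (A3), each of the lists $\gamma_3,\dots,\gamma_6$ and $\gamma_9,\dots,\gamma_{12}$ is a rearrangement of $R_3,\dots,R_6$. Choose $c_1,c_2\in\{1,2\}$, and then $c_3,\dots,c_6\in[1,h]$, so that
\begin{equation}\label{mid}
C_1=G_k^{-1}\quad\text{as permutations of }\Sigma\times\Z/h .
\end{equation}
The shift of $C_1$ lies in $[-3h,3h]$. Choose $c_7,c_8\in\{1,2\}$ so that
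$$(\gamma_7^{c_7}\gamma_8^{c_8})^{-1}C_1^{-1}V^{-1}\tau^{7h}$$
has sheet part zero. Its shift lies in $[h,13h]$, so it equals $\gamma_9^{c_9}\cdots\gamma_{12}^{c_{12}}$ for some $c_9,\dots,c_{12}\in[h,13h]$. Then $C_1C_2V=\tau^{7h}$, and (\ref{total}) gives $A'[0,Q')=\tau^{qh}$. This is (A1).

Put $n_1=q/2$, $n_7=K-60h$, and $n_{j+1}=n_j+c_j+1$ for $j\ne6$. Then $n_6+c_6\le q/2+5h<n_7$ and $n_{12}+c_{12}<K$. The new blocks are disjoint, and they contain at most $\sum_j(c_j+1)Q\le60hQ$ integers. This gives (b).

Let $J$ be the product over the passes before pass $n_j$. Then
$$A'[0,s_j')=JU_j,\qquad A'[0,t_j')=J(\gamma_j\tau^h)^{c_j}U_j\,\tau R_jH_j .$$
Therefore $H_j'=\tau^{c_jh}R_j^{c_j}H_j$, which commutes with $R_j$. Also $v(U_j')=v(U_j)+\sum_{i<j}c_iv(R_i)$. So (A2) and (A3) hold.

For (c), discard the old cells whose numbers lie in a block. Discard the new cells that are not contained in an old cell; there are at most $Q$ of these. Discard the passes with $q/2\le n\le q/2+5h$ or $n\ge K-60h$. The total measure discarded is at most $L/Q+70h/K$. For the remaining $\theta$ we have $A'(\theta)=A(\theta)$. If $\theta$ is in a pass $n<q/2$, then $\psi'=\tau^{nh}\psi$, and this point has bit $0$. In the other remaining passes $\psi'=\tau^{nh}C_1\psi$, and this point has bit $1$. By (\ref{mid}), $p_k\psi'=\psi$ in both cases.
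\end{proof}

\begin{proof}[Proof of Proposition \ref{Real}]
Apply Lemma \ref{Step} inductively, making the choices by a fixed rule. We obtain $\alpha_k,A_k,Y_k,S_k,\psi_k$, which depend only on $G_1,\dots,G_k$. By (a) the parameters converge, uniformly in $\bG$, to a parameter with data $\alpha,A,Y,S$. So the length vector $\lambda_\bG$ of $S$ is continuous in $\bG$.

By (b), and since $\sum_kh_{k-1}/q_k<\infty$, the measures of the exceptional sets in (c) are summable. Hence almost every $y\in Y$ satisfies $y\in Y_{k-1}\cap Y_k$ and $p_k\psi_k(y)=\psi_{k-1}(y)$ for all large $k$. This defines a point $\psi(y)\in X_\bG$ whose coordinate at stage $k$ is $\psi_k(y)$ for large $k$.

Each $\psi_k$ carries normalized Lebesgue measure on $Y_k$ to the uniform measure, and $Y_k\to Y$ in measure. So $\psi$ is measure preserving. It is injective where it is defined, because $\psi_k(y)$ locates $y$ in an interval of length $1/Q_k$. Hence $\psi$ is an isomorphism of measure spaces.

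We have $|\alpha-\alpha_k|\le2/(Q_kQ_{k+1})$. So $\theta+\alpha$ and $\theta+\alpha_k$ lie in the same cell of stage $k$, except on a set of measure $2/Q_{k+1}$. By the Borel--Cantelli lemma, for almost every $y$ we get $\psi_k(Sy)=\psi_k(S_ky)=\tau\psi_k(y)$ for all large $k$. Thus $\psi S=T_\bG\psi$.

Suppose that $S$ is ergodic. Then $\alpha$ is irrational. Restrict any $S$-invariant probability measure to $\{z=0\}$ and project it to the circle. The result is invariant under rotation by $\alpha$, so it is a multiple of Lebesgue measure. The fibers are finite, so the given measure is absolutely continuous. By ergodicity it is normalized Lebesgue measure.
\end{proof}

\section{Whirly Interval Exchanges Attached to Trees}
\indent\indent We first replace the tree by a linear system over $\F_2$. Take an unknown $a(\nu,j)$ for each finite sequence $\nu$ and each $j\in\N$. Its \emph{level} is the length of $\nu$. Add one \emph{auxiliary} unknown on each level; it will occur in no equation. For a tree $\Gamma$, let $\mathcal E(\Gamma)$ be the system
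$$a(\emptyset,0)=1,\qquad a(\nu,j)=a(\nu,j+1)+a(\nu^\frown j,0),\qquad a(\nu,0)=0\ \ (\nu\notin\Gamma).$$
The middle equation is imposed for all $\nu$ and $j$. Each equation involves at most two levels. A solution is \emph{level-finite} if it has only finitely many nonzero entries on each level.

\begin{lemma}\label{Tree}
$\mathcal E(\Gamma)$ has a level-finite solution if and only if $\Gamma$ has an infinite branch.
\end{lemma}
\begin{proof}
Given a branch $(j_0,j_1,\dots)$, put $a((j_0,\dots,j_{s-1}),j)=1$ for $s\ge0$ and $j\le j_s$, and set all other unknowns to $0$. This is a level-finite solution. Conversely, take a level-finite solution and suppose $a(\nu,0)=1$. Then $\nu\in\Gamma$. Since $a(\nu,j)=0$ for large $j$, there is a $j$ with $a(\nu^\frown j,0)=1$. Starting from $\nu=\emptyset$ we obtain a branch.
\end{proof}

Number all the unknowns as $a_1,a_2,\dots$, so that on each level the auxiliary unknown comes first. Let $b(i)\le i$ be the index of the auxiliary unknown on the level of $a_i$. We call $i$ auxiliary if $b(i)=i$.

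Let $\beta=(\beta_i)$ be the assignment that is $1$ at each $a(\emptyset,j)$ and $0$ elsewhere. It solves $\mathcal E(\Gamma)$, but it is not level-finite. Let $W_n\subset\F_2^{n-1}$ be the space of solutions of the homogeneous forms of those equations that involve only $a_1,\dots,a_{n-1}$. These equations hold for $a$ exactly when $(a_i+\beta_i)_{i<n}\in W_n$. By a fixed rule, choose vectors $w_1,\dots,w_{n-1}$ that span $W_n$; we omit $n$ from their notation. We identify $\F_2$ with $\{0,1\}\subset\Z$, and truncate $\beta$ to its first $n-1$ entries when needed.

\medskip
\noindent{\bf The construction.} Let $\kappa(\s)\in\{0,1\}$ be the sum modulo $2$ of the two coordinates of $\s$. Let $(\zeta_n)$ be a sequence in which every integer occurs infinitely often. We divide the stages $k\ge1$ into consecutive \emph{rounds} $n=1,2,\dots$. Round $n$ has $3n+1$ stages, in the following order. The sheet part of $G_k$ is zero except in (3) and (5).
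\begin{enumerate}
\item[(1)] \emph{Memory stages} $[n,1],\dots,[n,n]$. At $[n,i]$ with $i<n$, the shift is the constant $e_{[n-1,i]}$. At $[n,n]$, the shift is $0$ if $n$ is auxiliary, and is $\kappa(\s)\,e_{[n,b(n)]}$ otherwise. For $d\in\Z^{n-1}$ write
$$\br d=\sum_{i<n}d_i\,e_{[n,i]} .$$
\item[(2)] \emph{Drift stages}, $n-1$ in number, with shifts $\kappa(\s)\br{w_1},\dots,\kappa(\s)\br{w_{n-1}}$.
\item[(3)] The \emph{first exchange stage} $m=m_n$, with $G_m=f_1$.
\item[(4)] Another $n-1$ drift stages $m+1,\dots,m+n-1$, with the same shifts as in (2).
\item[(5)] The \emph{second exchange stage} $m'=m_n'=m+n$, with $G_{m'}=f_2$.
\item[(6)] A \emph{whirl stage} $k$, with $G_k=\tau^{\zeta_n}$.
\end{enumerate}
This defines $\bG$. Define $\bG'$ in the same way, with the single change
$$G'_{m_n}=f_1\,\tau^{\br\beta}\qquad\text{in each round }n.$$
Write $(X,\mu,T)$ and $(X',\mu',T')$ for the two stacking constructions, and $g_k,g_k'$ for the shifts. We use the notation $B_k,Z_k$ in both spaces. Each $G_k$ and $G_k'$ depends on the membership of only finitely many sequences in $\Gamma$. So $\bG$ and $\bG'$ depend continuously on $\Gamma$.

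We record four facts, valid for both systems.

\smallskip
(F1) Except at whirl stages, each value of a shift is a sum of distinct numbers $e_j$ with $j$ an earlier memory stage. If $j$ is a memory stage of round $n$, then $e_j$ occurs in this way at no more than $2n+1\le3j$ stages.

(F2) The sheet $\s_k$ changes only at exchange stages. Let $\omega_n$ be its common value at the stages in (1) and (2) of round $n$. Then
$$\s_{m_n}=\omega_n+\xi_{m_n}f_1,\qquad\omega_{n+1}=\omega_n+\xi_{m_n}f_1+\xi_{m_n'}f_2 .$$
Put $\kappa_n=\kappa(\omega_n)$. By (\ref{indep}), the $\kappa_n$ are independent and uniformly distributed.

(F3) The uniform measure on any one tower of stage $m_n$ projects to the uniform measure on the whole of stage $m'_{n-1}-1$. Indeed, an exchange stage sends a tower uniformly onto two towers, and any other stage sends it uniformly onto one. The two exchanges involved use $f_1$ and $f_2$.

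(F4) The involution $\Theta(\s,z)=(\s+f_1+f_2,z)$ preserves $\kappa$, so it commutes with every $G_k$ and $G_k'$. It therefore acts on $X$ and on $X'$. It preserves the measures and all the bits.

\smallskip
The theorem will follow from three claims.

\begin{claim}\label{C1}
$T$ and $T'$ are ergodic, uniformly whirly, and of rank at most two.
\end{claim}
\begin{proof}
The argument is the same for both. Let $\varphi$ be a function of one coordinate $x_j$. By (\ref{power}) and (F3), for large $n$ the average of $\varphi(T^tx)$ over $0\le t<h_{m_n}$ equals $\int\varphi\,d\mu$ on $Z_{m_n}$. Such functions are dense in $L^2$, so $T$ is ergodic. By (\ref{power}) we also have $T^{h_k}\to\mathrm{Id}$, so $T$ is rigid.

Fix $\zeta\in\Z$ and $0<\e<\frac14$. Let $k$ run through the whirl stages with $G_k=\tau^\zeta$, and put $M_k=\lfloor\e q_k\rfloor h_{k-1}$. For $x\in Z_k$ we have
$$(T^{M_k}x)_{k-1}=\tau^{\zeta\eta}x_{k-1},\qquad\eta=\xi(\tau^{M_k}x_k)-\xi(x_k).$$
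The variable $\eta$ is independent of $x_{k-1}$, and it takes each of the values $\pm1$ with probability tending to $\e$. Hence, for all measurable $E$ and $F$,
$$\mu(T^{M_k}E\cap F)\longrightarrow(1-2\e)\mu(E\cap F)+\e\mu(T^\zeta E\cap F)+\e\mu(T^{-\zeta}E\cap F).$$
In particular $T^{M_k}\in U_{3\e}$ for large $k$. Taking the supremum over $\zeta$ and using ergodicity gives
$$\sup\{\mu(T^tE\cap F):\ T^t\in U_{3\e}\}\ge\e\,\mu(E)\mu(F).$$
So $T$ is uniformly whirly.

Finally let $k=m_n'$. For $\s\in\{0,f_1\}$ and $j\in\Z/h_k$, let $L(\s,j)$ be the set of $x$ for which $x_k$ is $(\s,j)$ or $(\s+f_2,j+e_k)$. These sets partition $X$, and $x_{k-1}$ is constant on each of them. The points $x$ with $T^jx\in L(\s,j)$ for all $0\le j<h_k$ form the base of a Rokhlin tower. By (\ref{power}), the two towers so obtained cover $Z_k$. Hence the rank is at most two.
\end{proof}

\begin{claim}\label{C2}
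If $\mathcal E(\Gamma)$ has a level-finite solution, then $T\cong T'$.
\end{claim}
\begin{proof}
Let $a$ be such a solution, with all auxiliary unknowns equal to $0$. In round $n$, write $(a_i+\beta_i)_{i<n}=\sum_r\epsilon_rw_r$ in $\F_2^{n-1}$. Put $\chi_k=\epsilon_r$ at both drift stages $k$ of that round that carry $w_r$. Put $\chi_k=0$ at all stages that are not drift stages.

We prescribe which bits the isomorphism is to reverse. Let $\rho_n(x)$ be the first coordinate of $\omega_n(x)$. Define $\eta_k(x)\in\F_2$ by $\eta_k=\chi_k$ if $k$ is not a memory stage, and by
$$\eta_{[n,i]}=\begin{cases}a_i\,\rho_{\max(n,\,i+1)}&\text{if $i$ is not auxiliary},\\[4pt] \displaystyle\sum_{r\ge n,\ b(r)=i}a_r\,\rho_{r+1}\,\kappa_r&\text{if $i$ is auxiliary}.\end{cases}$$
The sum is finite because $a$ is level-finite. Let $\xi_k'\in\{0,1\}$ be $\xi_k+\eta_k$ modulo $2$. Put
\begin{equation}\label{Dk}
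D_k(x)=\sum_{j\le k}\chi_je_j+\sum_{l>k}\big(\xi_l'\,g_l'(\s_l)-\xi_l\,g_l(\s_l)\big)\pmod{h_k}.
\end{equation}
Whirl stages contribute $0$ to the second sum, and $e_j\equiv0\pmod{h_k}$ for $j>k$. So by (F1) the sum is finite, and expanding it gives $D_k=\sum_{j\le k}c_je_j$ with $|c_j|\le3j+1$.

We check that $c_k\equiv\eta_k\pmod2$. This is clear unless $k=[n,i]$ is a memory stage. In that case the following stages contribute to $c_k$ modulo $2$.
\begin{itemize}
\item The stage $[n+1,i]$ contributes $\eta_{[n+1,i]}$.
\item If $i=b(n)<n$, the stage $[n,n]$ contributes $\kappa_n\eta_{[n,n]}=a_n\rho_{n+1}\kappa_n$.
\item If $i<n$, the drift stages of round $n$ contribute $(\kappa_n+\kappa(\s_m))(a_i+\beta_i)$, and the stage $m=m_n$ contributes $\xi_m\beta_i$. By (F2), $\kappa_n+\kappa(\s_m)=\xi_m=\rho_n+\rho_{n+1}$. So these contributions add up to $a_i(\rho_n+\rho_{n+1})$.
\end{itemize}
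If $i$ is not auxiliary, the total is $a_i\rho_n$ for $i<n$ and $a_n\rho_{n+1}$ for $i=n$. If $i$ is auxiliary, the third contribution vanishes, and the second supplies the term $r=n$ of the defining sum. In every case the total is $\eta_{[n,i]}$.

Put $x_k'=\tau^{D_k}x_k$. If $x\notin B_k$, Lemma \ref{Parity} shows that $x_k'$ has bit $\xi_k'$. Since $\eta_k=0$ at exchange stages, (\ref{down}) and (\ref{Dk}) then show that $x_k'$ projects to $x_{k-1}'$ in the construction $\bG'$. So for almost every $x$ there is a point $\Phi(x)\in X'$ with $\Phi(x)_k=x_k'$ for all large $k$.

The number $D_k$ is a function of $\s_k$ and of the bits above stage $k$. By (\ref{indep}), $x_k'$ is uniformly distributed, so $\Phi$ is measure preserving. By (\ref{power}), $D_k(Tx)=D_k(x)$ for large $k$, so $\Phi T=T'\Phi$. Finally, $\Phi(x)$ determines $\s_k$ and $\xi_k'$ for large $k$. It therefore determines $\eta_k$, $\xi_k$, $D_k$ and $x_k$ for large $k$. So $\Phi$ is injective on a set of full measure, and it is an isomorphism.
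\end{proof}

The converse needs two computations within one round $n$. As before, $m=m_n$ and $m'=m_n'$. For an auxiliary index $b<n$ and a vector $d$ with $n-1$ entries, define a function $X'\to\F_2$ by
$$\ell_{b,d}=d_b+\sum_{b<i<n,\ b(i)=b}d_i\,\kappa_i\pmod2 .$$

\begin{lemma}\label{Small}
Let $y\in Z_0\subset X'$, and let $d\in\Z^{n-1}$ satisfy $|d_i|\le2n$. If $y'\in X'$ and $y'_{m-1}=\Theta\tau^{\br d}y_{m-1}$, then
$$\xi_{[b,b]}(y')=\xi_{[b,b]}(y)+\ell_{b,d}(y)\pmod2 .$$
\end{lemma}
\begin{proof}
By (F4) we may omit $\Theta$. We show by downward induction on $k\le m-1$ that $y_k'=\tau^Dy_k$, where $D$ is an integer combination of the $e_j$ with $j\le k$ a memory stage. By Lemma \ref{Parity}, the bits of $y$ and $y'$ at stage $k$ differ exactly when $k$ is a memory stage whose coefficient is odd. If they agree, $D$ is unchanged modulo $h_{k-1}$ at the next stage down. If they differ, $D$ changes by $\pm g_k'(\s_k)$. Each coefficient is changed in this way at most twice, so Lemma \ref{Parity} continues to apply.

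Let $\eta_k\in\F_2$ be the difference of the bits at stage $k$. We have $\eta_{[n,i]}=d_i$ for $i<n$, and $\eta_{[n,n]}=0$. For $i\le r<n$ we have $\eta_{[r,i]}=\eta_{[r+1,i]}$, except that the term $\kappa_r\eta_{[r,r]}$ is added when $i=b(r)<r$. So $\eta_{[r,r]}=d_r$ when $r<n$ is not auxiliary. Summing over $r$ gives $\eta_{[b,b]}=\ell_{b,d}(y)$.
\end{proof}

Put $M=e_m+e_{m'}$. For $x\in X$ and $y\in X'$ define vectors in $\Z^{n-1}$ by
$$u(x)=(-1)^{\kappa(\s_m)}\sum_{r=1}^{n-1}\xi_{m+r}\,w_r,\qquad u'(y)=(-1)^{\kappa(\s_m)}\sum_{r=1}^{n-1}\xi_{m+r}\,w_r+(-1)^{\xi_m}\beta .$$
Here the sheets and bits are those of $x$ in the first formula and those of $y$ in the second. All entries have absolute value at most $n$.

\begin{lemma}\label{Big}
Let $d\in\Z^{n-1}$ satisfy $|d_i|\le n$. For $x\in Z_{m-1}\subset X$ and $y\in Z_{m-1}\subset X'$,
$$(T^{M-\br d}x)_{m-1}=\Theta\tau^{\br{u(x)-d}}x_{m-1},\qquad(T'^{\,M-\br d}y)_{m-1}=\Theta\tau^{\br{u'(y)-d}}y_{m-1}.$$
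Moreover, $T^{M-\br d}x$ has the same bits as $x$ at the stages $m+1,\dots,m'-1$, and its sheet at stage $m$ is $\s_m(x)+f_2$.
\end{lemma}
\begin{proof}
By (\ref{power}), the coordinate at stage $m'$ is shifted by $M-\br d$. We descend using (\ref{down}) and Lemma \ref{Parity}. The bit at stage $m'$ is reversed. So at stage $m'-1$ the sheets differ by $f_2$, and the positions differ by $e_m-\br d$.

At a drift stage $m+r$ the bits agree, but the values of $\kappa$ are opposite. So the difference of positions increases by $(-1)^{\kappa(\s_m)}\xi_{m+r}\br{w_r}$.

At stage $m$ the bit is reversed. The difference of sheets becomes $f_1+f_2$, and $e_m$ vanishes modulo $h_{m-1}$. In $X'$ the difference of positions also increases by $(-1)^{\xi_m}\br\beta$. Throughout, the coefficients of the $e_{[n,i]}$ are at most $2n$ in absolute value, as Lemma \ref{Parity} permits.
\end{proof}

\begin{claim}\label{C3}
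If $T\cong T'$, then $\mathcal E(\Gamma)$ has a level-finite solution.
\end{claim}
\begin{proof}
Let $\Phi:X\to X'$ be an isomorphism. In round $n$, define for $y\in X'$
$$\delta_n(y)=u'(y)-u(\Phi^{-1}y)\bmod2=\beta+\sum_{r=1}^{n-1}\big(\xi_{m+r}(y)+\xi_{m+r}(\Phi^{-1}y)\big)w_r .$$
This vector lies in $\beta+W_n$. So it satisfies every equation that involves only $a_1,\dots,a_{n-1}$. We shall show that on each level it usually agrees with one fixed finitely supported vector.

Fix an auxiliary index $b$. Let $\varphi=\xi_{[b,b]}:X'\to\F_2$, and put
$$F(y)=\varphi(\Phi\Theta\Phi^{-1}y)+\varphi(y).$$
This function does not depend on $n$. Below, $o(1)$ refers to $n\to\infty$.

\smallskip
\emph{Step 1: a formula for $F$.} For $x\in Z_{m-1}$ put $\widehat x=T^{M-\br{u(x)}}x$. By Lemma \ref{Big}, $\widehat x_{m-1}=\Theta x_{m-1}$. Divide $Z_{m-1}$ into the sets on which $\s_m,\xi_{m+1},\dots,\xi_{m'-1}$ are constant. On each of them, $x\mapsto\widehat x$ is a power of $T$. By the last sentence of Lemma \ref{Big}, their images are disjoint. So $x\mapsto\widehat x$ maps $Z_{m-1}$ onto its image injectively and preserves measure.

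There are a stage $j$ and a set $N\subset X$ with $\mu(N)<1/100$ such that $\varphi\circ\Phi$ agrees off $N$ with a function of $x_j$. Let $m>j$. Then $\varphi(\Phi\widehat x)=\varphi(\Phi\Theta x)$ unless $x\notin Z_{m-1}$, or $\widehat x\in N$, or $\Theta x\in N$. These exceptions have measure at most $2/100+o(1)$.

On the other hand, put $y=\Phi x$. Then $\Phi\widehat x=T'^{\,M-\br{u(x)}}y$. If $y\in Z_0$, Lemma \ref{Big} gives
$$(\Phi\widehat x)_{m-1}=\Theta\tau^{\br{u'(y)-u(x)}}y_{m-1},$$
and Lemma \ref{Small} gives $\varphi(\Phi\widehat x)=\varphi(y)+\ell_{b,\delta_n(y)}(y)$. Since $\mu'(Z_0)>99/100$, we conclude that
\begin{equation}\label{formula}
\mu'\{y:\ F(y)\ne\ell_{b,\delta_n(y)}(y)\}\le\tfrac3{100}+o(1).
\end{equation}

\emph{Step 2: averaging along a tower.} Choose a function $F_0$ of one coordinate with $\mu'\{F\ne F_0\}<1/100$. For $\delta\in\F_2^{n-1}$, let $\Omega(\delta,\cdot)$ be the indicator of $\{F_0\ne\ell_{b,\delta}\}$. For large $n$ it depends only on the coordinate at stage $m'_{n-1}-1$, since that coordinate determines $\kappa_1,\dots,\kappa_{n-1}$.

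Suppose that $y\in Z_m$ and $\Phi^{-1}y\in Z_m$, and let $0\le t<h_m$. By (\ref{power}), applied in both spaces, $\delta_n(T'^{\,t}y)=\delta_n(y)$ and $(T'^{\,t}y)_m=\tau^ty_m$. Hence, by (F3),
$$\frac1{h_m}\sum_{t=0}^{h_m-1}\Omega\big(\delta_n(T'^{\,t}y),\,T'^{\,t}y\big)=\mu'\{F_0\ne\ell_{b,\delta_n(y)}\}.$$
On the right, $\delta_n(y)$ is held fixed when the measure is computed. Integrate over $y$, and use the invariance of $\mu'$ and (\ref{formula}). Exchanging $F$ and $F_0$ twice costs at most $2/100$, so
$$\int\mu'\{F\ne\ell_{b,\delta_n(y)}\}\,d\mu'(y)\le\tfrac5{100}+o(1).$$
By Markov's inequality, for all large $n$ the set of $y$ with
\begin{equation}\label{near}
\mu'\{F\ne\ell_{b,\delta_n(y)}\}<\tfrac14
\end{equation}
has measure greater than $1/2$.

\smallskip
\emph{Step 3: the solution.} The $\kappa_i$ are independent and uniform. So two affine functions of finitely many $\kappa_i$ with different coefficients disagree on a set of measure at least $1/2$. Therefore exactly one function of the form
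$$a_b+\sum_{i>b,\ b(i)=b}a_i\kappa_i,\qquad\text{with finitely many }a_i\ne0,$$
differs from $F$ on a set of measure less than $1/4$. This defines the $a_i$ on the level of $b$, independently of $n$. By (\ref{near}), for all large $n$ the set of $y$ such that $\delta_n(y)_i=a_i$ for every $i<n$ on this level has measure greater than $1/2$.

Doing this for every $b$ gives a level-finite assignment $a$. Take any equation of $\mathcal E(\Gamma)$. It involves at most two levels. For large $n$ there is thus a point $y$ for which $\delta_n(y)$ agrees with $a$ on all the unknowns in that equation. The vector $\delta_n(y)$ satisfies the equation, so $a$ does too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
Let $\lambda(\Gamma)=\lambda_\bG$ and $\lambda'(\Gamma)=\lambda_{\bG'}$ be given by Proposition \ref{Real}. Both depend continuously on $\Gamma$. Claim \ref{C1} and Proposition \ref{Real} give (i), and ergodicity shows that $\pi$ is irreducible. Lemma \ref{Tree}, Claim \ref{C2} and Claim \ref{C3} give (ii).

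The map $\lambda\mapsto T_{\lambda,\pi}$ is continuous into $\mathrm{Aut}([0,1))$. So the set of isomorphic pairs is the projection of the closed set $\{(\lambda,\lambda',\Phi):\Phi T_{\lambda,\pi}=T_{\lambda',\pi}\Phi\}$, and it is analytic. By (ii) and Theorem \ref{IF} it is complete analytic.
\end{proof}

\begin{corollary}\label{Inv}
Let $\mathcal C$ be either the class of uniquely ergodic, uniformly whirly exchanges of $64$ intervals, or the class of ergodic automorphisms of rank at most two. No Borel subset of $\mathrm{Aut}([0,1))^2$ agrees with isomorphism on $\mathcal C\times\mathcal C$. In particular, $\mathcal C$ cannot be classified by a Borel assignment of invariants that are compared by a Borel relation.
\end{corollary}
\begin{proof}
By Theorem \ref{Main}, the trees with an infinite branch would be the preimage of such a set under a continuous map.
\end{proof}

\begin{corollary}
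There is a stratum of translation surfaces in which the pairs of unit area surfaces with isomorphic vertical flows form a complete analytic set.
\end{corollary}
\begin{proof}
Glue the vertical sides of the unit square by a translation, and glue the top to the bottom by $T_{\lambda,\pi}$. The resulting surface depends continuously on $\lambda$, and its cone angles depend only on $\pi$. Its vertical flow is the suspension of $T_{\lambda,\pi}$ under the constant roof $1$. Isomorphic transformations have isomorphic suspensions. Conversely, if $T_{\lambda,\pi}$ is ergodic, then the ergodic components of the time-one map are copies of $T_{\lambda,\pi}$. So the flow determines the transformation, and Theorem \ref{Main} reduces the trees with an infinite branch to isomorphism of these flows. That relation is analytic, as before.
\end{proof}

\renewcommand{\abstractname}{Comments}
\begin{abstract}
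The idea of detecting a branch of a tree through commuting involutions comes from \cite{FRW}. Trees were used to produce non-Borel actions of abelian groups by S.~Solecki \cite{So}. The stacking constructions are relatives of M.~Keane's generalized Morse sequences \cite{Kea}, and Section 2 follows the method of periodic approximation of \cite{KS,AK}. Intervals whose endpoints lie close together on a rotation orbit appear in W.~A.~Veech \cite{V69}. The whirl stages adapt the argument of \cite{GW} that a generic automorphism is whirly. J.~King \cite{Ki} proved that the centralizer of a rank one transformation is the weak closure of its powers. J.~Kwiatkowski and Y.~Lacroix \cite{KL} showed that this fails in a strong way from rank two on, and our construction depends on a failure of that kind. The number $64$ has not been optimized, and we do not claim Keane's infinite distinct orbit condition for the examples.
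\end{abstract}

\end{document}
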